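\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\qed{\hfill$\Box$}
\newcommand{\RL}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\IND}{\mathbb I}
\newcommand{\CC}{\mathcal C}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\vspace{0.1in}{\sc #1}}

\title{Sphere-Covering with Small or Zero Error:\\
A Linear Lower Bound for $\ell_p$ Balls and Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\bf Abstract}
{\small
\begin{quote}
Let $\RL^n$ be covered, apart from a fraction $\eps$, by translates of a ball defined by a single-letter distortion measure. We ask how far the density of such a covering must exceed the volume bound. For a wide class of convex distortion measures, including those that define the simplex and the $\ell_p$ balls with $1\le p<\infty$, we show that the least density has exact order $\log(1/\eps)$ throughout the range $e^{-n}\le\eps\le1/2$. We also show that a complete covering has density at least a constant times $n$. Together with Rogers' upper bound, this determines the covering densities of all these bodies to within a factor $O(\log n)$. A linear lower bound for the Euclidean ball was proved by Coxeter, Few and Rogers in 1959. For the cross-polytope and the simplex it was not known, as far as we are aware, whether the covering density is unbounded. Consequences are given for high-resolution data compression, for Lee codes, and for the degree-diameter problem in abelian groups.

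\vspace{0.2in}
{\bf Index Terms} -- Sphere covering, covering density, data compression, maximum principle.
\end{quote}
}

\section{Introduction}

Let $\rho:\RL\to[0,\infty]$ be a convex function with $\rho(0)=0$, and let the distortion between two points $x,y\in\RL^n$ be
\[
\rho_n(x,y)=\frac1n\sum_{i=1}^n\rho(x_i-y_i).
\]
For a fixed $D>0$, the ball of radius $D$ around $y$ is $y+B$, where
\[
B=\Big\{u\in\RL^n:\ \sum_{i=1}^n\rho(u_i)\le nD\Big\}.
\]
We write $V$ for the volume of $B$. A {\em codebook} $\CC$ is a finite union of cosets of a lattice $\Lambda\subset\RL^n$, with repetitions allowed, and its {\em blowup} is $[\CC]_D=\CC+B$. If $\langle f\rangle$ denotes the average of a $\Lambda$-periodic function $f$, then the {\em density} and the {\em error} of $\CC$ are
\[
\lambda(\CC)=\Big\langle\sum_{y\in\CC}\IND_{y+B}\Big\rangle,
\qquad
e(\CC)=1-\langle\IND_{[\CC]_D}\rangle .
\]
For every measurable $f\ge0$ we have
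\begin{equation}
\Big\langle\sum_{y\in\CC}f(\cdot-y)\Big\rangle=\frac{\lambda(\CC)}{V}\int f .
\label{eq:avg}
\end{equation}
The object of this paper is
\[
\theta_n(\eps)=\inf\{\lambda(\CC):\ e(\CC)\le\eps\},\qquad 0\le\eps<1 .
\]
Periodicity is only a convenience: given any arrangement of balls, we can keep those that meet a large cube and repeat them periodically. In particular, $\theta_n(0)$ is the usual translative covering density of $B$.

Kontoyiannis \cite{K} found the exponential cost of almost-covering a product space by single-letter balls, for general measures and mass functions. In the present setting, the answer at the exponential scale is that the volume bound is tight. Indeed, for $n\ge3$,
\begin{equation}
1-\eps\ \le\ \theta_n(\eps)\ \le\ \min\{\log(1/\eps),\ n\log n+n\log\log n+5n\}.
\label{eq:known}
\end{equation}
[All logarithms are natural.] The lower bound compares volumes. The first upper bound is random coding: independent uniform centers of density $\lambda$ on a large torus have expected error at most $e^{-\lambda}$. The second is Rogers' theorem \cite{rogers}. What (\ref{eq:known}) does not tell us is whether any overlap at all is necessary:
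\[
(*)\quad
\begin{cases}
\mbox{\em Can the volume bound be approached with small or zero error,}\\
\mbox{\em or must every codebook waste about as much as a random one?}
\end{cases}
\]
We show that the waste is unavoidable. For a broad class of distortion measures there is a constant $c>0$ such that, for all $n$ and $\eps$,
\begin{equation}
\theta_n(\eps)\ \ge\ c\,\min\{n,\ \log(1/\eps)\}.
\label{eq:main}
\end{equation}
Three settings in which $(*)$ arises are described next.

\head{Example 1. (Covering Densities)}
If $\rho(u)=|u|^p$ then $B$ is an $\ell_p$ ball, and for $p=1$ it is the cross-polytope. If $\rho(u)=u$ for $u\ge0$ and $\rho(u)=\infty$ for $u<0$, then $B$ is a simplex. For $p=2$, Coxeter, Few and Rogers \cite{CFR} proved that $\theta_n(0)\ge(e^{-3/2}+o(1))n$, and Erd\H{o}s, Few and Rogers \cite{EFR} studied the overlap in partial coverings. The proof in \cite{CFR} rests on solid angles of Delaunay simplices and is specific to Euclidean distance. For simplices in high dimension, the best earlier lower bound we know of is $1+2^{-3n-7}$, proved for lattice coverings by Xue and Zong \cite{XZ}; see \cite{FXZ} for dimensions three and four. We know of no earlier bound that grows with $n$ for any fixed $p\ne2$. It was recently shown that {\em some} convex bodies, constructed for the purpose, have covering density of order $n\log n$ \cite{OA2}, and that every convex body has a lattice covering of density $O(n\log n)$ \cite{OA1}; see also \cite{LL}. By Corollary~1 below, the simplex and all the $\ell_p$ balls are within a logarithmic factor of this worst case.

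\head{Example 2. (Lossy Data Compression)}
Suppose that data distributed uniformly on $[0,\ell]^n$ are to be described with distortion at most $D$, except with probability $\eps$. Refined asymptotics for the best codebook size at a fixed $\eps$ are given, for memoryless sources, in \cite{KV} and \cite{tan}. Converses that add up the contributions of individual balls gain nothing, for a uniform source, from letting $\eps$ tend to zero. Corollary~2 shows that at high resolution reliability has a definite price, equal to $\log\log(1/\eps)+O(1)$ nats.

\head{Example 3. (Lee Codes and Cayley Graphs)}
How large can an abelian group be if it has $n$ generators and diameter $d$? The relations among the generators form a lattice that covers $\ZZ^n$ with Lee balls of radius $d$, so for large $d$ this is a covering problem for the cross-polytope \cite{DF}. Directed graphs lead to the simplex in the same way. For $d\ge n^2$, Corollary~3 improves the counting bounds in both problems by a factor of order $n$.

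\vspace{0.1in}

Several ideas in the proofs come from elsewhere. The argument for the simplex adapts the one used by Bukh and Chao \cite{BC} to find empty axis-parallel boxes. In the general case we move a point orthogonally to the few constraints that it nearly violates. This idea comes from discrepancy theory \cite{LM}, and Jones and McPartlon \cite{JM} applied it to coverings of the sphere by caps. We combine it with a moving barrier, in the spirit of \cite{BSS}, and with the doubling of variables used for viscosity solutions \cite{CIL}. The main new difficulty is that $B$ may have flat faces, so that all of its curvature may lie in the few directions we have given up. It is handled by inequality (\ref{eq:heavy}) below.

Section~2 treats the simplex, for which the proof is short and the constant explicit. Section~3 states the general result, Theorem~2, and derives its corollaries. Theorem~2 is proved in Section~4, and two technical lemmas are proved in the Appendix.

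\section{The One-Sided Case}

In this section $\rho(u)=u$ for $u\ge0$ and $\rho(u)=\infty$ otherwise, so that $B$ is a simplex. Density and error are invariant under affine maps, so the shape and size of the simplex play no role. Let
\[
\lambda_n=\frac{n^n}{(n+1)^{n-1}}>\frac{n+1}{e}.
\]

\head{Theorem 1.} {\em Every codebook $\CC$ satisfies
\[
e(\CC)\ge\Big(1-\frac{\lambda(\CC)}{\lambda_n}\Big)_+^n .
\]
Hence $\theta_n(\eps)\ge\lambda_n(1-\eps^{1/n})$, and in particular $\theta_n(0)>(n+1)/e$.}

\head{Remark 1.} Since $1-e^{-x}\ge(1-e^{-1})\min\{1,x\}$ for $x\ge0$, Theorem~1 gives (\ref{eq:main}) with $c=e^{-1}(1-e^{-1})$. For the tetrahedron it gives $\theta_3(0)\ge27/16$, compared with the bound $25/18$ obtained for lattice coverings in \cite{FXZ}.

\vspace{0.1in}

{\em Proof of Theorem 1}: Let $E_t=\{x\in\RL^{n+1}:\sum_ix_i=t\}$. After an affine change of variables, the centers lie in $E_0$, the points to be covered lie in $E_1$, and $y$ covers $x$ if and only if $y\le x$ in every coordinate. Put $h=1/n$, and for $\xi\in E_{1+h}$ define
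\[
\sigma(\xi)=\sum_{y\in\CC:\ y\le\xi}\ \min_i\,(\xi_i-y_i).
\]
The simplex $\{u\in E_{1+h}:u\ge0\}$ has $(1+h)^n$ times the volume of a ball, and the smallest coordinate of a uniform point in it has mean $(1+h)/(n+1)^2$. So by (\ref{eq:avg}),
\begin{equation}
\frac{\langle\sigma\rangle}{h}=\frac{\lambda(\CC)(1+h)^{n+1}}{h(n+1)^2}=\frac{\lambda(\CC)}{\lambda_n}.
\label{eq:sigma}
\end{equation}

Fix $\xi$. For each center $y\le\xi$, choose an index $i$ that minimizes $\xi_i-y_i$. Let $\xi'$ be obtained from $\xi$ by subtracting all these minima from the corresponding coordinates. Then $\xi'\le\xi$, the coordinates of $\xi'$ sum to $1+h-\sigma(\xi)$, and every center $y\le\xi$ has $\xi'_i\le y_i$ for some $i$. Consequently, a point $x\in E_1$ with $x_i<\xi_i'$ for all $i$ is not covered. Such points occupy a fraction $(1-\sigma(\xi)/h)_+^n$ of the simplex $\{x\in E_1:x\le\xi\}$.

If $\xi$ is uniform modulo $\Lambda$, then so is a uniform point of this simplex. Therefore $e(\CC)\ge\langle(1-\sigma/h)_+^n\rangle$, and the result follows from Jensen's inequality and (\ref{eq:sigma}). \qed

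\section{The General Case}

From now on $\rho:\RL\to[0,\infty)$ is convex, $\rho(0)=0$, and $\rho(u)\to\infty$ as $|u|\to\infty$. It need not be symmetric. We assume that, for some $K<\infty$ and $\eta\in(0,1]$, at least one of the following conditions holds:
\begin{itemize}
\item[$(A)$] $\rho'(u)^2\le K(1+\rho(u))^{1-\eta}$ for every $u$ and every subgradient $\rho'(u)$.
\item[$(B)$] $\rho$ has a locally Lipschitz derivative, and $\rho''\le K(1+\rho)^{1-\eta}$ almost everywhere.
\end{itemize}
Every Lipschitz $\rho$ satisfies $(A)$. The function $|u|^p$ satisfies $(A)$ with $\eta=2/p-1$ when $1\le p<2$, and it satisfies $(B)$ with $\eta=2/p$ when $p\ge2$. The letters $c$ and $C$ denote positive constants that depend only on $\rho$ and $D$, and may change from line to line.

\head{Theorem 2.} {\em There are constants $c,C>0$ such that, for all $n\ge1$, every codebook with $\lambda(\CC)\le cn$ has
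\[
e(\CC)\ge e^{-C\lambda(\CC)}.
\]
In particular, (\ref{eq:main}) holds.}

\head{Remark 2.} In view of (\ref{eq:known}), Theorems~1 and~2 determine $\theta_n(\eps)$ up to a constant factor for all $\eps\ge e^{-n}$. For smaller $\eps$, including $\eps=0$, a gap of order $\log n$ remains. We do not close it, and it is open for the Euclidean ball too. Some condition on $\rho$ is necessary: if $\rho$ vanishes on $[-1,1]$ and is infinite elsewhere, then $B$ is a cube and $\theta_n(0)=1$.

\vspace{0.1in}

We now return to the three examples. The first corollary is immediate from the two theorems and (\ref{eq:known}).

\head{Corollary 1. (Covering Densities)} {\em Let $B$ be a simplex, or an $\ell_p$ ball with $p\in[1,\infty)$ fixed. For $n\ge2$ its translative covering density satisfies
\[
cn\le\theta_n(0)\le Cn\log n .
\]}

Next take $\rho(u)=|u|^p$. Let $N_n(\ell,\eps)$ be the least number of balls that cover all but a fraction $\eps$ of $[0,\ell]^n$, and write
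\[
R_S=\log\ell-\log\big(2\Gamma(1+1/p)\big)-\frac1p\log(peD)
\]
for the Shannon lower bound on the rate.

\head{Corollary 2. (Data Compression)} {\em Uniformly over $\ell\ge n^{1+1/p}$ and $e^{-n}\le\eps\le1/2$,
\begin{align*}
\log N_n(\ell,\eps)&=nR_S+\tfrac12\log n+\log\log(1/\eps)+O(1),\\
\log N_n(\ell,0)&=nR_S+\tfrac32\log n+O(\log\log n).
\end{align*}
The lower bounds hold for every $\ell>0$.}

\vspace{0.1in}

{\em Proof}: Here $V=(2\Gamma(1+1/p))^n(nD)^{n/p}/\Gamma(1+n/p)$, so Stirling's formula gives $\log(\ell^n/V)=nR_S+\frac12\log n+O(1)$. Repeating a finite set of centers with period $\ell\ZZ^n$ shows that $N_n(\ell,\eps)\ge\theta_n(\eps)\ell^n/V$.

Conversely, take a codebook with error at most $\eps/3$ and density at most $2\theta_n(\eps/3)$. Translate it uniformly at random, and keep the centers whose balls meet $[0,\ell]^n$. These centers lie in a cube of side $\ell+2(nD)^{1/p}$, whose volume is at most $C\ell^n$. Markov's inequality, applied to their number and to the uncovered fraction, gives $N_n(\ell,\eps)\le C\theta_n(\eps/3)\ell^n/V$. Now use (\ref{eq:known}) and (\ref{eq:main}). \qed

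\head{Corollary 3. (Lee Codes and Cayley Graphs)} {\em There are absolute constants $c,C>0$ for which the following hold.
\begin{itemize}
\item[$(i)$] A code in $\ZZ_q^n$ with Lee covering radius $d$ has at least $cn\cdot n!\,q^n/(2d+n)^n$ words.
\item[$(ii)$] An abelian group with $n$ generators whose Cayley graph has diameter $d$ has order at most $C(2d+n)^n/(n\cdot n!)$.
\item[$(iii)$] If the directed Cayley graph has diameter $d$, then the order is at most $(d+n)^n/(\lambda_n\,n!)$.
\end{itemize}}

{\em Proof}: Lift the code, or the zero element of the group, to a periodic subset of $\ZZ^n$. In $(i)$ and $(ii)$, rounding to the nearest integer point shows that the $\ell_1$ balls of radius $d+n/2$ around this set cover $\RL^n$. Each has volume $(2d+n)^n/n!$, and Theorem~2 applies after rescaling. In $(iii)$, rounding down gives a covering by simplices of volume $(d+n)^n/n!$, and Theorem~1 applies. \qed

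\vspace{0.1in}

The idea behind Theorem~2 is as follows. Smoothing $\rho$ by the heat flow makes the balls shrink, and after enough smoothing a typical point is uncovered. We then undo the smoothing gradually, and follow a minimizer of a potential that is infinite inside the growing balls. If the density is a small multiple of $n$, then far fewer than $n$ balls are close to the minimizer at any time. The second-order conditions for a minimum, applied in the remaining directions, show that the minimum hardly increases. So it stays finite, and an uncovered point survives.

To make this precise we need some notation. Let $Z$ be a standard normal vector, and for $t\ge0$ let
\[
H_tf(u)=E\,f\big(u+\sqrt{t/n}\,Z\big),\qquad\mbox{so that}\qquad \partial_tH_tf=\frac1{2n}\Delta H_tf .
\]
We use the same notation for functions of one variable. Define
\[
\phi(v)=\min_{u\in\RL}\Big\{\rho(u)+\frac n2(v-u)^2\Big\},\qquad
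\phi_t=H_t\phi,\qquad
L_t(u)=n+\sum_{i=1}^n\phi_t(u_i),
\]
and put $R=n(1+D)$. The set $\{L_0\le R\}$ is a slight enlargement of $B$. We have $L_t=H_{t-t'}L_{t'}$ for $t'\le t$, and $L_t\ge L_0\ge n$ by convexity. Finally, with $k=4(1+1/D)$, let
\[
G(r)=\log\big(1+(R/r)^{kn}\big),\qquad r\ge n .
\]
This function is positive, decreasing and convex. Differentiating and using $q/(1+q)\le\log(1+q)$, we find that
\begin{equation}
r|G'(r)|\le knG(r),\qquad rG''(r)\le2k^2nG(r).
\label{eq:G1}
\end{equation}
Also, since $\log(1+q)\ge q/2$ for $q\in[0,1]$,
\begin{equation}
G(R+a)\ge\tfrac12e^{-ka},\qquad a\ge0 .
\label{eq:G2}
\end{equation}

The next two lemmas hold for all sufficiently large $n$, and are proved in the Appendix. Distances and norms are Euclidean.

\head{Lemma 1.} {\em $(i)$ Let $t\ge0$ and $I\subset\{1,\ldots,n\}$. Under $(A)$,
\[
\sum_{i\in I}\phi_t'(u_i)^2\le K(|I|/n)^\eta L_t(u).
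\]
Under $(B)$ the same bound holds for $\sum_{i\in I}\phi_t''(u_i)$ (almost everywhere, if $t=0$).

$(ii)$ $\operatorname{dist}(u,B)^2\ge\frac2n\,(L_0(u)-R)$ for all $u$.

$(iii)$ $\vol\{L_0\le R\}\le CV$.}

\head{Lemma 2.} {\em Let $T=\lceil n^{1/4}\rceil$. There is a constant $\gamma>0$, depending only on $\rho$ and $D$, such that for $0\le t\le T$:

$(i)$ $\vol\{L_t\le R+a\}\le CVe^{a/D-\gamma t}$ for $0\le a\le R$.

$(ii)$ $\int G(L_t(u))\,du\le CVe^{-\gamma t}$.}

\section{Proof of Theorem 2}

For bounded $n$ we may take $c$ so small that $cn\le1/2$, and then $e(\CC)\ge1-\lambda(\CC)\ge e^{-2\lambda(\CC)}$. So assume that $n$ is large. Fix a codebook $\CC$ of density $\lambda$, and put
\[
\kappa=\delta n ,
\]
where $\delta\in(0,1)$ is a small constant to be chosen in Step~2. Until then, the constants $c,C$ do not depend on $\delta$.

There are three steps. In the first we define the potential and bound the rate at which its minimum can increase. In the second we deduce that, if $\lambda$ is a small enough multiple of $n$, then half of all points lie within distance one of a point that is uncovered with room to spare. In the third we turn this into a bound on the error.

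\subsection{Step 1: The differential inequality}

Let $w_j=e^{\gamma j/2}$ for $j\ge0$. Let $R_t$ be the continuous function of $t\ge0$ with $R_0=R+1$ and slope $w_j^{-\eta}$ on $[j,j+1]$. Then $R_t\le R+C$ for all $t$. With $\nu=2/\eta$, define the barrier
\[
b(a)=(1-a)_+^3\,a^{-\nu}\quad\mbox{for }a>0,\qquad b(a)=\infty\quad\mbox{for }a\le0 .
\]
On $(0,\infty)$ it is nonincreasing, convex and twice continuously differentiable, and
\begin{equation}
1+b(a)\ge c\,a^{-\nu},\qquad b''(a)\le C\,a^{-\nu-2},\qquad 0<a<1 .
\label{eq:b}
\end{equation}
For $j=0,\ldots,T-1$ and $t\in[j,j+1]$, the potential is
\[
\Phi_j(t,x)=\sum_{y\in\CC}\bigg\{\sum_{i=0}^jw_i\,H_{t-i}(G\circ L_i)(x-y)\;+\;w_j\,b\big(L_t(x-y)-R_t\big)\bigg\}.
\]
We call the two kinds of terms its {\em smooth part} and its {\em barrier part}.

The function $\phi$ grows at least linearly and $\phi'$ is Lipschitz. Hence, for fixed $n$, each $G\circ L_i$ and its first two derivatives are $O((1+|u|)^{-kn})$. So the sums in the smooth part converge locally uniformly, and for $t>j$ they may be differentiated term by term. The barrier part is a locally finite sum. Thus $\Phi_j$ is $\Lambda$-periodic in $x$ and continuous with values in $[0,\infty]$. For $t>j$ it is twice continuously differentiable wherever it is finite.

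Let $\psi_0$ be any smooth $\Lambda$-periodic function with $0\le\psi_0\le\kappa$, put $\psi_t=H_t\psi_0$, and define
\begin{equation}
m_j(t)=\min_{x,\xi\in\RL^n}\big\{\Phi_j(t,x)+\kappa|x-\xi|^2-\psi_t(\xi)\big\}.
\label{eq:m}
\end{equation}
By periodicity and compactness, the minimum is attained and $m_j$ is continuous with values in $(-\infty,\infty]$. Since $\Phi_{j-1}(j,\cdot)\le\Phi_j(j,\cdot)$,
\begin{equation}
m_{j-1}(j)\le m_j(j),\qquad j\ge1 .
\label{eq:switch}
\end{equation}
We will show that, if $\delta$ is small enough, then at every $t\in(j,j+1]$ with $m_j(t)<0$,
\begin{equation}
\limsup_{t'\uparrow t}\frac{m_j(t')-m_j(t)}{t-t'}\le C\delta^\eta\kappa\,w_j^{-\eta}.
\label{eq:dini}
\end{equation}

Fix such a $t$, write $w=w_j$, and let $(x,\xi)$ attain the minimum in (\ref{eq:m}). Since $\psi_t\le\kappa$, we have $\Phi_j(t,x)<\kappa$.

\vspace{0.1in}
{\em Nearby centers.} Let $y_1,\ldots,y_N$ be the centers for which $a_l=L_t(x-y_l)-R_t$ is less than one, ordered so that $0<a_1\le\cdots\le a_N<1$. By Jensen's inequality and (\ref{eq:G2}),
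\[
H_{t-j}(G\circ L_j)(x-y_l)\ge G\big(L_t(x-y_l)\big)\ge G(R+C)\ge c .
\]
So by (\ref{eq:b}), the center $y_l$ contributes at least $cw\,a_l^{-\nu}$ to $\Phi_j(t,x)$. It follows that
\begin{equation}
\sum_{l=1}^Nw\,a_l^{-\nu}\le C\kappa,\qquad
l\le\frac{C\kappa}{w}\,a_l^\nu\quad(1\le l\le N),\qquad
\frac Nn\le\frac{C\delta}{w}.
\label{eq:count}
\end{equation}
In particular $N\le n$ if $\delta$ is small.

\vspace{0.1in}
{\em Derivatives.} Put
\[
g_l=\nabla L_t(x-y_l),\qquad \alpha_l=w|b'(a_l)|,\qquad \beta_l=w\,b''(a_l).
\]
The Hessian of $G\circ L_i$ is $G''(L_i)\nabla L_i\nabla L_i^\top-|G'(L_i)|\Hess L_i$, and $\Hess L_i$ is diagonal and nonnegative. (For $i=0$ this holds almost everywhere, which suffices because the gradient is Lipschitz and $t>0$.) Therefore
\begin{equation}
\Hess_x\Phi_j=\Gamma+\sum_l\beta_l\,g_lg_l^\top-Q,
\label{eq:hess}
\end{equation}
where
\begin{align*}
\Gamma&=\sum_{y}\sum_{i\le j}w_i\,H_{t-i}\big[G''(L_i)\nabla L_i\nabla L_i^\top\big](x-y),\\
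Q&=\sum_{y}\sum_{i\le j}w_i\,H_{t-i}\big[|G'(L_i)|\Hess L_i\big](x-y)+\sum_l\alpha_l\Hess L_t(x-y_l).
\end{align*}
The matrix $\Gamma$ is positive semidefinite and $Q$ is diagonal. Let $q_1\ge\cdots\ge q_n\ge0$ be the diagonal entries of $Q$ in decreasing order. The smooth part, $L_t$ and $\psi_t$ all solve the heat equation, so
\begin{equation}
-\partial_t\big[\Phi_j(t,x)-\psi_t(\xi)\big]=\frac1{2n}\big[\tr(Q-\Gamma)+\Delta\psi_t(\xi)\big]-w^{-\eta}\sum_l\alpha_l .
\label{eq:dt}
\end{equation}
Using the same pair $(x,\xi)$ at time $t'$, we see that the left side of (\ref{eq:dini}) is at most (\ref{eq:dt}).

\vspace{0.1in}
{\em The second-order condition.} Since $(x,\xi)$ is a minimizer, for all $v,v'\in\RL^n$,
\begin{equation}
v^\top(\Hess_x\Phi_j)\,v+2\kappa|v-v'|^2-v'^\top(\Hess\psi_t)\,v'\ge0 .
\label{eq:second}
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\{g_1,\ldots,g_N\}^\perp$, and let $\Pi^\perp$ be the complementary projection, which has rank at most $N$. Take $v=\Pi v'$ in (\ref{eq:second}) and sum over $v'$ in an orthonormal basis. By (\ref{eq:hess}),
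\[
\Delta\psi_t(\xi)\le\tr\big(\Pi(\Gamma-Q)\big)+2\kappa N .
\]
The diagonal entries of $\Pi^\perp$ lie in $[0,1]$ and sum to at most $N$, so
\[
\tr(Q-\Gamma)+\Delta\psi_t(\xi)\le\tr\big(\Pi^\perp(Q-\Gamma)\big)+2\kappa N\le q_1+\cdots+q_N+2\kappa N .
\]
By (\ref{eq:count}), $\kappa N/n\le C(\delta/w)^\eta\kappa$. Thus (\ref{eq:dini}) will follow once we show that
\begin{equation}
\frac{q_1+\cdots+q_N}{2n}\le C(\delta/w)^\eta\kappa+w^{-\eta}\sum_l\alpha_l .
\label{eq:target}
\end{equation}

\vspace{0.1in}
{\em Proof of (\ref{eq:target}) under $(B)$.} Let $I$ index the $N$ largest entries of $Q$, and apply Lemma~1$\,(i)$ to each term of $Q$. In the smooth part use (\ref{eq:G1}) and $\Phi_j(t,x)<\kappa$. In the barrier part use $L_t(x-y_l)\le Cn$. This gives
\[
q_1+\cdots+q_N\le Cn\,(N/n)^\eta\Big(\kappa+\sum_l\alpha_l\Big)\le Cn\,(\delta/w)^\eta\Big(\kappa+\sum_l\alpha_l\Big),
\]
which implies (\ref{eq:target}) as soon as $C\delta^\eta\le1$.

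\vspace{0.1in}
{\em Proof of (\ref{eq:target}) under $(A)$.} Now there is no useful direct bound on the curvature, and we use minimality a second time. Taking $v'=0$ in (\ref{eq:second}) gives, in the order of positive semidefinite matrices,
\begin{equation}
Q\preceq\Gamma+\sum_l\beta_l\,g_lg_l^\top+2\kappa\,{\rm Id}.
\label{eq:psd}
\end{equation}
Let $h\ge0$ be an integer with $2h+1\le N$, and let $I$ index the $2h+1$ largest entries of $Q$. Let $W$ be the space of vectors supported on $I$ and orthogonal to $g_1,\ldots,g_h$. Then $\dim W\ge h+1$, and the trace of $Q$ on $W$ is at least $q_{2h+1}\dim W$. The trace of a positive semidefinite matrix on $W$ is at most the sum of its diagonal entries over $I$. By Lemma~1$\,(i)$, (\ref{eq:G1}) and $\Phi_j(t,x)<\kappa$,
\[
\sum_{i\in I}\Gamma_{ii}\le Cn(|I|/n)^\eta\kappa,\qquad
\sum_{i\in I}(g_l)_i^2\le Cn(|I|/n)^\eta .
\]
So taking the trace of (\ref{eq:psd}) on $W$ and dividing by $\dim W$ yields
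\begin{equation}
q_{2h+1}\le C\Big(\frac n{h+1}\Big)^{1-\eta}\Big(\kappa+\sum_{l>h}\beta_l\Big).
\label{eq:heavy}
\end{equation}
Sum this over $h$, using $q_{2h+2}\le q_{2h+1}$ and $\sum_{h<l}(h+1)^{\eta-1}\le l^\eta/\eta$:
\[
q_1+\cdots+q_N\le Cn^{1-\eta}\Big(N^\eta\kappa+\sum_ll^\eta\beta_l\Big).
\]
Since $\nu\eta=2$, it follows from (\ref{eq:b}) and (\ref{eq:count}) that
\[
\sum_ll^\eta\beta_l\le C(\kappa/w)^\eta\sum_la_l^{2}\cdot w\,a_l^{-\nu-2}\le C(\kappa/w)^\eta\kappa .
\]
Also $N\le C\kappa/w$. Hence $q_1+\cdots+q_N\le Cn(\delta/w)^\eta\kappa$. This proves (\ref{eq:target}), and with it (\ref{eq:dini}).

\subsection{Step 2: Uncovered points are never far away}

Fix $\delta$ so small that Step~1 applies and that the right sides of (\ref{eq:dini}), summed over all $j\ge0$, add up to less than $\kappa/8$. This choice depends only on $\rho$ and $D$. Let
\[
U=\{\xi:\ \mbox{there is an $x$ with $|x-\xi|\le1$ and $\Phi_0(0,x)\le\kappa$}\}.
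\]
This set is closed and periodic. We claim that, for some constant $c_0>0$,
\begin{equation}
\lambda\le c_0n\qquad\mbox{implies}\qquad\langle\IND_U\rangle\ge1/2 .
\label{eq:U}
\end{equation}

Suppose instead that $\langle\IND_U\rangle<1/2$. Since $U^c$ is open, we can choose $\psi_0$ in Step~1 so that it vanishes on $U$ and $\langle\psi_0\rangle\ge\kappa/4$. If $\xi\notin U$, then $\Phi_0(0,x)+\kappa|x-\xi|^2\ge\kappa$ for every $x$. Hence
\begin{equation}
m_0(0)\ge0 .
\label{eq:m0}
\end{equation}

Now consider time $T$. Let $J$ be the set of $x$ at which the barrier part of $\Phi_{T-1}(T,x)$ vanishes. By (\ref{eq:avg}) and Lemma~2$\,(i)$,
\[
\langle\IND_{J^c}\rangle\le C\lambda e^{-\gamma T}\le1/16
\]
for $\lambda\le n$ and $n$ large. The heat flow preserves integrals, so by (\ref{eq:avg}) and Lemma~2$\,(ii)$ the smooth part has average at most
\[
C\lambda\sum_{i\ge0}w_ie^{-\gamma i}\le C\lambda\le\kappa/16,
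\]
provided $c_0$ is small enough. Since $\langle\psi_T\rangle=\langle\psi_0\rangle$ and $\psi_T\le\kappa$,
\[
\big\langle\IND_J\,(\Phi_{T-1}(T,\cdot)-\psi_T)\big\rangle\le\frac\kappa{16}-\frac\kappa4+\frac\kappa{16}=-\frac\kappa8 .
\]
Taking $\xi=x$ in (\ref{eq:m}), we get $m_{T-1}(T)\le-\kappa/8$.

Let $t$ decrease from $T$ to $0$. By (\ref{eq:switch}), the minimum does not increase when we pass from one interval to the next. Within each interval it is continuous, and it obeys (\ref{eq:dini}) for as long as it is negative. By the choice of $\delta$, the total increase allowed by (\ref{eq:dini}) is less than $\kappa/8$. So the minimum never reaches zero, and $m_0(0)<0$. This contradicts (\ref{eq:m0}) and proves (\ref{eq:U}).

\subsection{Step 3: From points to volume}

Suppose that $\lambda\le c_0n$, and let $F$ be the complement of $[\CC]_D$. Take $\xi\in U$ and a corresponding $x$, and write $a_y=L_0(x-y)-R$. Since $\Phi_0(0,x)\le\kappa$,
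\[
a_y>1\quad\mbox{for all }y\in\CC,\qquad\sum_{y\in\CC}G(R+a_y)\le\kappa .
\]
By Lemma~1$\,(ii)$, the convex set $y+B$ is at distance at least $d_y=\sqrt{2a_y/n}$ from $x$. It therefore lies in a half-space $\{z:(e_y,z-x)\ge d_y\}$ for some unit vector $e_y$.

Let $\sigma^2=1/(kn)$. The point $x+\sigma Z$ is uncovered if $|(e_y,\sigma Z)|<d_y$ for all $y$. Each of these conditions fails with probability at most
\[
e^{-d_y^2/(2\sigma^2)}=e^{-ka_y}\le1/2 .
\]
\v{S}id\'ak's inequality \cite{sidak} states that, for any centered jointly Gaussian variables $W_i$ and any $d_i>0$,
\[
\Pr\{|W_i|<d_i\mbox{ for all }i\}\ge\prod_i\Pr\{|W_i|<d_i\}.
\]
It extends to countable families by taking limits. Together with (\ref{eq:G2}), it gives
\[
\Pr\{x+\sigma Z\in F\}\ge\exp\Big(-2\sum_ye^{-ka_y}\Big)\ge e^{-4\kappa}.
\]
Since $|z-\xi|^2\le2|z-x|^2+2$ for all $z$, the density of $\xi+\sqrt2\,\sigma Z$ is everywhere at least $2^{-n/2}e^{-kn/2}$ times that of $x+\sigma Z$. The average of $\Pr\{\xi+\sqrt2\,\sigma Z\in F\}$ over all $\xi$ equals $e(\CC)$. So by (\ref{eq:U}),
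\begin{equation}
e(\CC)\ge\tfrac12\,2^{-n/2}e^{-kn/2-4\kappa}\ge e^{-C_0n}
\label{eq:crude}
\end{equation}
for a constant $C_0$. This holds for {\em every} codebook of density at most $c_0n$.

Finally, let $0<\lambda\le c_0n$ and put $M=\lfloor c_0n/\lambda\rfloor\ge c_0n/(2\lambda)$. The union of $M$ independent translates of $\CC$, each uniform modulo $\Lambda$, is a codebook of density $M\lambda\le c_0n$. Its expected error is $e(\CC)^M$. Applying (\ref{eq:crude}) to it gives $e(\CC)^M\ge e^{-C_0n}$, and therefore
\[
e(\CC)\ge e^{-(2C_0/c_0)\lambda}.
\]
This completes the proof. \qed

\section*{Appendix}

{\em Proof of Lemma 1}: The function $\phi$ is the Moreau envelope of $\rho$, and we use its standard properties. It is convex, $0\le\phi\le\rho$, and $\phi'$ is $n$-Lipschitz. If $u$ attains the minimum that defines $\phi(v)$, then $\phi(v)\ge\rho(u)$, and $\phi'(v)=n(v-u)$ is a subgradient of $\rho$ at $u$. So $\phi$ inherits $(A)$ with the same $K$ and $\eta$. Under $(B)$, the map $u\mapsto v=u+\rho'(u)/n$ is a locally bi-Lipschitz bijection, and almost everywhere
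\[
\phi''(v)=\frac{\rho''(u)}{1+\rho''(u)/n}\le\rho''(u).
\]
So $\phi$ inherits $(B)$ as well. By Jensen's inequality, either condition passes from $\phi$ to $\phi_t$. Part $(i)$ now follows from H\"older's inequality and the fact that $L_t\ge n$:
\[
\sum_{i\in I}(1+\phi_t(u_i))^{1-\eta}\le|I|^\eta L_t(u)^{1-\eta}\le(|I|/n)^\eta L_t(u).
\]

For $(ii)$, if $z\in B$ then
\[
\sum_i\phi(u_i)\le\sum_i\rho(z_i)+\frac n2|u-z|^2\le nD+\frac n2|u-z|^2 .
\]

For $(iii)$, assume $(A)$ first. Bounding $\rho$ below by a tangent line at $v$ gives
\[
\phi(v)\ge\rho(v)-\frac{\rho'(v)^2}{2n}\ge\rho(v)-\frac{K(1+\rho(v))}{2n}.
\]
So for $n\ge K$, the inequality $L_0(v)\le R$ implies $\sum_i\rho(v_i)\le nD+C$. By convexity this implies $v\in(1+C/(nD))B$, a set of volume at most $e^{C/D}V$. Under $(B)$, the set $\{L_0\le R\}$ is contained in the image of $B$ under the map $u_i\mapsto u_i+\rho'(u_i)/n$, $1\le i\le n$. On $B$ the Jacobian of this map is
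\[
\prod_i\Big(1+\frac{\rho''(u_i)}n\Big)\le\exp\Big(\frac Kn\sum_i(1+\rho(u_i))\Big)\le e^{K(1+D)},
\]
and $(iii)$ follows. \qed

\vspace{0.1in}

{\em Proof of Lemma 2}: Write $S(u)=\sum_i\phi(u_i)$ and $v(r)=\vol\{S\le r\}$, and let $V^*=v(nD)$. By Lemma~1$\,(iii)$, $V^*\le CV$. Although $\phi$ depends on $n$, it always lies between $\rho$ and the envelope for $n=1$. Both are fixed convex functions that tend to infinity in both directions, and this makes the constants below independent of $n$.

Since $S$ is convex and $S(0)=0$,
\begin{equation}
v(r)\le V^*\big(r/(nD)\big)^n,\qquad r\ge nD .
\label{eq:poly}
\end{equation}
By the Brunn--Minkowski inequality, $\log v$ is concave. Let $s$ be its right derivative at $nD$. Then $s>0$ because $v$ is unbounded, $s\le1/D$ by (\ref{eq:poly}), and
\begin{equation}
v(nD+a)\le V^*e^{sa},\qquad a\in\RL .
\label{eq:tangent}
\end{equation}
Put $z(s')=\int_\RL e^{-s'\phi}$. For $s'>s$, (\ref{eq:tangent}) gives
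\begin{equation}
z(s')^n=s'\int_0^\infty v(r)e^{-s'r}dr\le\frac{s'}{s'-s}\,V^*e^{-snD}.
\label{eq:laplace}
\end{equation}
Taking $s'=2s$ and using $V^*\le e^{nD}z(1)^n$, we get
\[
\int_\RL e^{-2s\rho}\le z(2s)\le2e^Dz(1)\le C .
\]
The left side tends to infinity as $s\downarrow0$. Hence $c\le s\le1/D$.

We claim that, for some constant $\gamma>0$,
\begin{equation}
\vol\{L_t\le R+a\}\le CVe^{sa-\gamma t},\qquad a\le R,\quad 0\le t\le T .
\label{eq:shrink}
\end{equation}
This contains part $(i)$. For $t\le1$ it follows from $L_t\ge L_0$ and (\ref{eq:tangent}), so let $1\le t\le T$ and put $\tau=t/n$.

Choose a constant $u_0$ with $\phi(\pm u_0)\ge1$ for all $n$. By convexity, $c\le\int_{-u_0}^{u_0}\phi''\le C$. Let $\chi(x)=E(\sqrt\tau Z_1-|x|)_+$. Taylor's formula with integral remainder gives
\[
\phi_t(u)-\phi(u)=\int_\RL\chi(u-x)\phi''(x)\,dx\ \ge\ \zeta(u),
\qquad\mbox{where}\quad\zeta(u)=\int_{-u_0}^{u_0}\chi(u-x)\phi''(x)\,dx .
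\]
We have $0\le\zeta\le C\sqrt\tau$ and $\int_{-1}^1\chi\ge c\tau$. Let $s'=s(1+1/n)$, and let $\mu$ be the probability measure with density $e^{-s'\phi}/z(s')$. This density is at least $c$ on $[-u_0-1,u_0+1]$, so $\int\zeta\,d\mu\ge2c_1\tau$ for a constant $c_1>0$.

Chernoff's bound says that a sum of independent $[0,\beta]$-valued variables, with total mean $m$, is at most $m/2$ with probability at most $e^{-m/(8\beta)}$. Hence the set $A=\{u:\sum_i\zeta(u_i)\le c_1t\}$ has
\[
\mu^n(A)\le e^{-ct/\sqrt\tau}\le e^{-c\sqrt n}.
\]
By (\ref{eq:laplace}), for $a\le R$,
\[
\vol\big(A\cap\{S\le nD+a\}\big)\le e^{s'(nD+a)}z(s')^n\mu^n(A)\le CnV^*e^{sa-c\sqrt n}.
\]
The inequality $L_t\le R+a$ always implies $S\le nD+a$, and outside $A$ it implies $S\le nD+a-c_1t$. So by (\ref{eq:tangent}),
\[
\vol\{L_t\le R+a\}\le V^*e^{sa}\big(e^{-sc_1t}+Cne^{-c\sqrt n}\big).
\]
Since $s\ge c$ and $t\le\lceil n^{1/4}\rceil$, this proves (\ref{eq:shrink}).

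For part $(ii)$, write
\[
\int G(L_t(u))\,du=\int_n^\infty|G'(r)|\,\vol\{L_t\le r\}\,dr,
\]
and note that $|G'(r)|\le k\min\{1,(R/r)^{kn}\}$. By (\ref{eq:shrink}), the range $r\le R$ contributes at most $CVe^{-\gamma t}$. For $r=R+a$ with $0\le a\le R$ we have $(R/r)^{kn}\le e^{-kna/(2R)}=e^{-2a/D}$, so by part $(i)$ this range also contributes at most $CVe^{-\gamma t}$. For $r\ge2R$, (\ref{eq:poly}) gives $\vol\{L_t\le r\}\le V^*(k/4)^n(r/R)^n$. Since $k\ge4$, this last range contributes at most
\[
CVR\,(k2^{-k-1})^n\le CVn\,8^{-n}\le CVe^{-\gamma t}.
\]
\qed

\end{document}
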